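\documentclass[a4paper, oneside, 11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,geometry,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{q}{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\interior}{int}

\title{Contact manifolds and Liouville h-cobordisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show, with no flexibility assumption, that closed contact manifolds with exact symplectomorphic symplectizations become contactomorphic after one product with $T^*S^1$. The same product makes Liouville domains with exact symplectomorphic completions deformation equivalent. We extend Courte's connected sum theorem to the critical index and, after a product with $\C^m$, to arbitrary Liouville h-cobordisms between fillable manifolds. Finally, in each odd dimension $\geq 5$, we find infinitely many pairwise non-contactomorphic contact structures which share both their almost-contact class and their symplectization.
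\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Courte proved in \cite{Cou14} that a contact manifold cannot be recovered from its symplectization. In dimension $\geq 5$, the two ends of a flexible Weinstein h-cobordism always have exact symplectomorphic symplectizations, and their diffeomorphism types may differ. One would like to know how much is lost.

\begin{q}
How different can two closed contact manifolds with exact symplectomorphic symplectizations be?
\end{q}

The paper \cite{Cou} bounds the difference from both sides. Its main result, theorem 2.1, says that the ends of a \emph{flexible Weinstein} h-cobordism of dimension $2n\geq 6$ become contactomorphic after $l$ connected sums with $S^k\times S^{2n-k-1}$. Here $2\leq k\leq n-1$, and $l$ is the size of a matrix representing the Whitehead torsion. As is pointed out there, a symplectomorphism of symplectizations only provides an invertible Liouville cobordism, to which the theorem is not known to apply. Its second result, theorem 3.1, gives two contact structures on one manifold which have the same symplectization and are told apart by their Chern classes. We go further in both directions.

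In section \ref{sec:stable} we prove a stabilization theorem whose only hypothesis is the one in the question: \emph{if $M$ and $M'$ have exact symplectomorphic symplectizations, then $M\times T^*S^1$ and $M'\times T^*S^1$ are contactomorphic}. One stabilization suffices, whatever the dimension and the torsion, and there is a version for compact Liouville domains and their closed boundaries (theorem \ref{main:circle}). We also extend the connected sum theorem to $k=n$ and, in the fillable case and after a product with $\C^m$, to all Liouville h-cobordisms (theorem \ref{main:sum}). For this we show that \emph{every Liouville domain becomes deformation equivalent to a Weinstein domain after a product with $\C^m$} (theorem \ref{main:weinstein}). Statements of this last kind were known up to symplectomorphism of the completions \cite{EG91,EOY}, which does not control the contact boundary (see \cite[remark 1.2]{EOY}), and up to deformation for torus bundle domains \cite{BC}.

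In section \ref{sec:almost} we show that stabilization is needed even when there is no formal obstruction. We construct infinitely many pairwise non-contactomorphic contact structures with the same symplectization, all homotopic as almost-contact structures. For recent work on the question in dimension three, see \cite{Iid}.

The strongest statement one could hope for is that the ends of every invertible Liouville cobordism become contactomorphic after connected sums alone, with no increase in dimension. We neither prove nor disprove it.

\section{Stabilization theorems}\label{sec:stable}

\subsection{Two classical devices}

Crossing with a circle kills Whitehead torsion, by the product formula \cite{KS65}. This is of no direct use to us, since there is no s-cobordism theorem for Liouville cobordisms. However, Siebenmann's wrapping construction \cite{Sie70} turns a diffeomorphism $\R\times M\to\R\times M'$ into a diffeomorphism $S^1\times M\to S^1\times M'$ without handle theory, and we use a dynamical version of it. We build a loop of Liouville vector fields on the cobordism, each of which may trap trajectories, such that the time-dependent field traps none. The loop is then assembled into one Liouville form on the product with $T^*S^1$, as in the movie construction of \cite{LST}; compare also the mapping tori of \cite{Hua20}.

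The second device is Jouanolou's \cite{Jou73}: a projective variety carries an affine bundle whose total space is an affine variety. We imitate this over a Liouville domain, with Donaldson's approximately holomorphic sections \cite{Don96} in place of holomorphic ones.

\subsection{Main results and proofs}

Contact structures are cooriented. The symplectization of $(M,\ker\alpha)$ is $SM=(\R\times M,e^t\alpha)$, and $M\times T^*S^1$ carries the contact structure $\ker(\alpha+p\,d\theta)$. Rescaling $p$ shows that, up to contactomorphism, the latter depends neither on $\alpha$ nor on the length of the circle.

For a Liouville domain $X$, we write $X\times T^*S^1$ and $X\times\C^m$ for the \emph{compact} domains $X\times D^*S^1$ and $X\times D^{2m}$ with rounded corners. Two Liouville domains are \emph{deformation equivalent} if they differ by a diffeomorphism and a homotopy of Liouville domain structures. By Gray's theorem their boundaries are then contactomorphic.

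We use the following results about cobordisms of dimension $2n\geq6$, with possibly empty negative boundary $\partial_-$.

\begin{itemize}
\item[(F1)] If the cobordism is built from handles of index $\leq n$, a non-degenerate $2$-form extending a Weinstein collar of $\partial_-$ is homotopic, relative to $\partial_-$, to the form of a flexible Weinstein structure. Two flexible structures which agree near $\partial_-$, and whose $2$-forms are homotopic relative to $\partial_-$, are Weinstein homotopic \cite[theorem 13.1 and chapter 14]{CE12}.
\item[(F2)] Any h-cobordism $W$ on a closed contact manifold $M$ has a flexible Weinstein structure. If $M'$ is its positive end, there is an exact symplectomorphism $SM\to SM'$ in the homotopy class of $M\hookrightarrow W\simeq M'$. If $M$ bounds a Weinstein domain $X$, the completions of $X$ and $X\cup W$ are exact symplectomorphic \cite[lemma 4.1, and the proofs of theorem 4.3 and corollary 4.5]{Cou14}.
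\end{itemize}

For $2\leq k\leq n$, let $Y_k\cong S^k\times D^{2n-k}$ be a tubular neighborhood of a round $k$-sphere in $\C^n$. Give it the flexible Weinstein structure in the formal class induced by $\C^n$, and put $P_k=\partial Y_k\cong S^k\times S^{2n-k-1}$. For $k<n$ the sphere can be taken in $\R^n$, so $P_k$ is the boundary of $T^*S^k\times\C^{n-k}$, as in \cite{Cou}.

\begin{thm}\label{main:circle}
\begin{enumerate}
\item Let $M$ and $M'$ be closed connected contact manifolds with exact symplectomorphic symplectizations. Then $M\times T^*S^1$ and $M'\times T^*S^1$ are contactomorphic.
\item Let $X$ and $X'$ be Liouville domains with exact symplectomorphic completions. Then $X\times T^*S^1$ and $X'\times T^*S^1$ are deformation equivalent. In particular their boundaries are contactomorphic closed manifolds.
\end{enumerate}
\end{thm}

\begin{thm}\label{main:weinstein}
For every $d$ there is an integer $m(d)$ such that, for every Liouville domain $X$ of dimension $2d$, the domain $X\times\C^{m(d)}$ is deformation equivalent to a Weinstein domain.
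\end{thm}

\begin{thm}\label{main:sum}
Let $W$ be a connected Liouville h-cobordism whose Whitehead torsion is represented by a matrix of size $l$. Let $M$ and $M'$ be contact manifolds of dimension $2n-1\geq5$ obtained in one of the following ways:
\begin{enumerate}
\item[(a)] $W$ is flexible Weinstein, and $M$ and $M'$ are its ends;
\item[(b)] $W$ is arbitrary, $\partial_-W$ bounds a Liouville domain $X$ of dimension $2d$, and
\[M=\partial(X\times\C^m),\qquad M'=\partial\big((X\cup W)\times\C^m\big),\qquad m>m(d).\]
\end{enumerate}
Then $M\#P_k^{\#l}$ and $M'\#P_k^{\#l}$ are contactomorphic for every $2\leq k\leq n$.
\end{thm}

\begin{rem}
\begin{enumerate}
\item Case (a) with $k<n$ is \cite[theorem 2.1]{Cou}, whose smooth model is due to Hatcher and Lawson \cite{HL76}.
\item In the situation of theorem \ref{main:circle}(1), each Liouville filling of $M$ has the same completion as some filling of $M'$: use the form $\lambda_0+dH_0$ from the proof below. Part (2) applies to all these pairs.
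\item Case (b) is false for $m=0$. McLean's exotic Weinstein balls \cite{McL09} are obtained from the standard ball by attaching a Weinstein h-cobordism with $l=0$. They have non-zero symplectic cohomology, so their boundaries are not standard \cite[corollary 6.5]{Sei08}.
\end{enumerate}
\end{rem}

\begin{ex}
The manifold $X'=L(7,2)\times D^5$ is obtained from $X=L(7,1)\times D^5$ by attaching an h-cobordism \cite{Mil61}. By (F2) they carry Weinstein structures to which theorem \ref{main:circle}(2) applies. But $L(7,1)\times S^{2m+4}$ and $L(7,2)\times S^{2m+4}$ are never diffeomorphic \cite{Mil61}. So $T^*S^1$ cannot be replaced by $\C^m$ in theorem \ref{main:circle}(2), and the connected sums cannot be dropped from theorem \ref{main:sum}(b).
\end{ex}

\begin{proof}[Proof of theorem \ref{main:circle}]
In both cases we have one manifold $S$ with two Liouville forms $\lambda_0$ and $\lambda_1=\lambda_0+dH$. Let $Z_i$ be the Liouville field of $\lambda_i$ and $t_i$ its cylindrical coordinate, so that $dt_i(Z_i)=1$. In case (2) we put $t_i=-\infty$ on the core of $\lambda_i$.

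Each $t_i$ is bounded above on the sublevel sets of the other. In case (2) this holds because the sublevel sets are compact. In case (1) it holds because the two negative ends coincide, being the only end of $S$ of finite volume. So, after adding a constant to $t_1$, we can choose $R,R'>0$ with
\begin{equation}\label{nested}
\{t_0\leq1\}\subset\{t_1<0\},\quad \{t_1\leq0\}\subset\{t_0<R-1\},\quad \{t_0\leq R+1\}\subset\{t_1<R'\}.
\end{equation}
Let $W$ be the compact cobordism $\{t_0\geq0,\ t_1\leq R'\}$.

\smallskip
\textit{Step 1: A loop of Liouville fields which traps nothing.}

Let $\chi:\R\to[0,1]$ be smooth, equal to $0$ near $(-\infty,0]$ and to $1$ on $[1,\infty)$. For $s\in[0,R]$ put $H_s=\chi(t_0-s)H$, and let $Z^s$ be the Liouville field of $\lambda_0+dH_s$. Then
\[Z^s=Z_0\ \text{ on }\{t_0\leq s\},\qquad Z^s=Z_1\ \text{ on }\{t_0\geq s+1\}.\]
In particular every $Z^s$ enters $W$ along $\partial_-W$ and exits along $\partial_+W$. Let $C\geq1$ bound $|dt_0(Z^s)|$ on $W$ for all $s$. Fix $T>R+R'+2$ and a smooth $T$-periodic function $\sigma:\R\to[0,R]$ with
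\[\sigma=R\ \text{ on }[0,R],\qquad \sigma=0\ \text{ on }[R+1/C,\ R+R'+1].\]

We claim that no solution of $x'(\theta)=Z^{\sigma(\theta)}(x(\theta))$ stays in $W$ for all $\theta\in[0,T]$. Suppose that one does. For $\theta\in[0,R]$, the function $t_0(x(\theta))$ has derivative $1$ whenever its value is at most $R$. Hence $t_0\geq R$ at time $R$. At time $R+1/C$ we still have $t_0\geq R-1$, so $t_1>0$ by \eqref{nested}. During the next $R'$ units of time the field is $Z^0$, which equals $Z_1$ on $\{t_1\geq0\}$ by \eqref{nested}. At the end of this period $t_1>R'$, a contradiction.

By periodicity, every solution in $W$ runs from $\partial_-W$ to $\partial_+W$ in time at most $2T$.

\smallskip
\textit{Step 2: Suspension.}

Put $G(x,\theta)=H_{\sigma(\theta)}(x)$. On $S\times T^*(\R/T\Z)$ consider the form
\[\Lambda=\lambda_0+dG+p\,d\theta-dp.\]
Its differential is $d\lambda_0+dp\wedge d\theta$, and its Liouville field is
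\[Z=Z^{\sigma(\theta)}+\partial_\theta+(p+\partial_\theta G)\,\partial_p.\]
The motion of $(x,\theta)$ is the one studied in step 1. The equation for $p$ is affine with bounded coefficients, so $p$ stays finite. Following $Z$ therefore defines a diffeomorphism
\[\partial_-W\times T^*(\R/T\Z)\longrightarrow\partial_+W\times T^*(\R/T\Z).\]
It is a contactomorphism, because the flow of $Z$ rescales $\Lambda$.

Near $\partial_-W$ we have $G=0$, and near $\partial_+W$ we have $G=H$. So the two contact forms are $\alpha_i+p\,d\theta-dp$, where $\alpha_0=\lambda_0|_{\partial_-W}$ and $\alpha_1=\lambda_1|_{\partial_+W}$. If $\varphi_i$ is the Reeb flow of $\alpha_i$, the map $(x,\theta,p)\mapsto(\varphi_i^{p}(x),\theta,p)$ pulls this form back to $\alpha_i+p\,d\theta$. This proves (1).

\smallskip
\textit{Step 3: Domains.}

In case (2), the domains $X_0=\{t_0\leq0\}$ and $X_1=X_0\cup W$, with the forms $\lambda_0$ and $\lambda_1$, are deformation equivalent to $X$ and $X'$. Take $P>\max|\partial_\theta G|$ and put
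\[U_0=X_0\times\{|p|\leq P\},\qquad U_1=X_1\times\{|p|\leq2P\}.\]
The field $Z$ points outwards along all faces of $U_0$ and $U_1$. A backward trajectory in $U_1$ lies over $X_0$ after time $2T$, and there $p'=p$. It thus reaches $\interior U_0$ within time $2T+1$. After rounding corners, $U_1\setminus\interior U_0$ is therefore a piece of a symplectization, and $(U_0,\Lambda)$ is deformation equivalent to $(U_1,\Lambda)$.

Finally, $\Lambda$ and $\lambda_i+p\,d\theta$ are primitives of the same symplectic form, and both Liouville fields point outwards along all faces of $U_i$. Linear interpolation joins them through Liouville domain structures. This proves (2).
\end{proof}

\begin{rem}
The first statement has a converse. The map in step 2 is a contactomorphism for the forms $\alpha_i+p\,d\theta-dp$ which is an isomorphism of affine line bundles over a diffeomorphism $M\times\R/T\Z\to M'\times\R/T\Z$. Suppose given any such map, preserving coorientations. The contact structures are affine connections with linear holonomy $\exp\int d\theta$, so the map lifts to the covers $\theta\in\R$. In the coordinates $t=-\theta$ and $z=-e^{-\theta}p$, these covers are $(SM\times\R,\lambda_0+dz)$ and $(SM'\times\R,\lambda_1+dz)$. For a map $(x,z)\mapsto(\psi(x),A(x)z+B(x))$, the contact condition says that $A$ is a positive constant and $\psi^*\lambda_1=A\lambda_0-dB$. Composing $\psi$ with a translation gives an exact symplectomorphism.
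\end{rem}

Theorem \ref{main:weinstein} rests on the following lemma. We write $\langle w,w'\rangle=\sum\bar w_jw'_j$.

\begin{lem}\label{peak}
For every $d$ there is an integer $m$ with the following property. Let $(S,\lambda)$ be an exact symplectic manifold of dimension $2d$, with a compatible almost complex structure $J$ and the associated metric, and let $K\subset S$ be compact. For $\kappa>0$ put $D=d+i\kappa\lambda\wedge$. If $\kappa$ is large, there is a $\C^m$-valued $1$-form $\beta$ on $S$ such that $\beta\circ J=-i\beta$ and, for every non-zero vector $v$ at a point of $K$,
\[\beta(v)\neq0,\qquad |D\beta(v,Jv)|\leq\sqrt\kappa\,|v|\,|\beta(v)|.\]
\end{lem}

\begin{proof}
We use the peak sections of \cite{Don96}. Around each $x\in K$ choose Darboux coordinates $z\in\C^d$, centered at $x$, with $J=i$ at $x$. They can be chosen on balls of a fixed radius, with $|J-i|=O(|z|)$ uniformly in $x$. On such a ball $\lambda=\frac12\Im\langle z,dz\rangle+df_x$. Fix a cut-off function $\psi$ equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. For an integer $R\geq4$ put
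\[\psi_x=\psi(\sqrt\kappa\,|z|/R),\qquad s_x=\psi_x\,e^{-i\kappa f_x-\kappa|z|^2/4}.\]
Then
\[Ds_x=\Big(d\psi_x-\frac\kappa2\,\psi_x\sum z_j\,d\bar z_j\Big)e^{-i\kappa f_x-\kappa|z|^2/4}.\]
The $(1,0)$-part of $d\bar z_j$ with respect to $J$ is $O(|z|)$. Hence, for large $\kappa$,
\[|(Ds_x)^{1,0}|\leq C\sqrt\kappa\,e^{-R^2/16}+C',\]
where $C$ is universal and $C'$ does not depend on $x$ or $\kappa$.

Take a maximal $\kappa^{-1/2}$-separated subset of $K$. By volume comparison, for large $\kappa$ the support of each corresponding $s_x$ meets fewer than $N=(20R)^{2d}$ of the others. So the subset splits into $N$ classes, within each of which the supports are disjoint. Summing the $s_x$ over each class gives a map $s:S\to\C^N$, and on $K$
\[|s|\geq\tfrac12,\qquad |(Ds)^{1,0}|\leq\sqrt N\big(C\sqrt\kappa\,e^{-R^2/16}+C'\big).\]
Fix $R$, depending only on $d$, so that $C\sqrt Ne^{-R^2/16}\leq1/16$. For large $\kappa$ we get $|(Ds)^{1,0}|\leq\frac14\sqrt\kappa\,|s|$ on $K$.

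Since the Stiefel manifold of unitary $d$-frames in $\C^{2d}$ is $2d$-connected, there is a $\C^{2d}$-valued $1$-form $\gamma$ with $\gamma\circ J=-i\gamma$ and $|\gamma(v)|=|v|$. Choose it independently of $\kappa$, and put $\beta=s\otimes\gamma$ and $m=2dN$. Then $|\beta(v)|=|s||v|$ and
\[D\beta(v,Jv)=-2i\,(Ds)^{1,0}(v)\otimes\gamma(v)+s\otimes d\gamma(v,Jv).\]
On $K$ this has norm at most $(\frac12\sqrt\kappa+O(1))|s||v|^2$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of theorem \ref{main:weinstein}]
Let $(S,\lambda)$ be the completion of $X$, with Liouville field $Z_S$ and with $\lambda=r\alpha$ on the end $\{r\geq1\}$. Choose a compatible $J$ with $\lambda=-dr\circ J$ on the end. If $g$ is a smooth non-decreasing function of $r$ which is constant on $X$, then
\begin{equation}\label{base}
d(g\lambda)(v,Jv)=g'\cdot\big(dr(v)^2+\lambda(v)^2\big)+g|v|^2\geq g|v|^2.
\end{equation}
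Let $h$ be a smooth convex function of $r$ which vanishes on $X$, with $h(2)=1$. Take $m,\kappa,\beta$ from lemma \ref{peak} for $K=X\cup\{r\leq2\}$, and set $m(d)=m$. With $w$ the coordinate on $\C^m$, put
\[\phi=|w|^2+h,\qquad U=\{\phi\leq1\}\subset K\times\C^m,\qquad \mu=2\Im\langle w,dw\rangle.\]
The domain $(U,\lambda+\mu)$ is a model for $X\times\C^m$. At each point of $\partial U$ we have $w\neq0$ or $h'>0$.

\smallskip
\textit{Step 1: Making $\phi$ strictly plurisubharmonic.}

Let $t\in[0,1]$. For a tangent vector $\xi$ to $S\times\C^m$, denote by $v$ its projection to $S$, and put
\[B=t\beta(v),\qquad A=Dw(\xi)-B.\]
Let $J_t$ be the almost complex structure for which the isomorphism $\xi\mapsto(v,A)$ is complex linear. With $\eta=Dw-2t\beta$ we have
\[Dw(\xi)=A+B,\quad Dw(J_t\xi)=i(A-B),\quad \eta(\xi)=A-B,\quad \eta(J_t\xi)=i(A+B).\]
Since $d|w|^2=2\operatorname{Re}\langle w,Dw\rangle$, it follows that
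\[\Lambda_t:=-d\phi\circ J_t=2\Im\langle w,\eta\rangle+h'\lambda.\]
Now $d\langle w,\eta\rangle=\langle Dw\wedge\eta\rangle+\langle w,D\eta\rangle$ and $D\eta=i\kappa\,w\,d\lambda-2tD\beta$. Therefore
\begin{equation}\label{levi}
\begin{split}
d\Lambda_t(\xi,J_t\xi)={}&4|A|^2+4|B|^2+2\kappa|w|^2|v|^2\\
&-4t\Im\langle w,D\beta(v,Jv)\rangle+d(h'\lambda)(v,Jv).
\end{split}
\end{equation}
By lemma \ref{peak}, the fourth term has absolute value at most
\[4\sqrt\kappa\,|w||v||B|\leq3|B|^2+\tfrac43\kappa|w|^2|v|^2.\]
With \eqref{base} we obtain, on $U$,
\begin{equation}\label{positive}
d\Lambda_t(\xi,J_t\xi)\geq4|A|^2+t^2|\beta(v)|^2+\big(\tfrac23\kappa|w|^2+h'\big)|v|^2.
\end{equation}
Thus $d\Lambda_t$ tames $J_t$ on all of $U$ if $t>0$, and along $\partial U$ for every $t$. Wherever it does, the Liouville field $Z$ of $\Lambda_t$ satisfies
\[d\phi(Z)=\Lambda_t(J_tZ)=d\Lambda_t(Z,J_tZ),\]
and $|Z|$ is comparable to $|d\phi|$. So $Z$ is gradient-like for $\phi$ there, and in particular points outwards along $\partial U$.

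For $t=1$, taming persists under a $C^2$-small perturbation of $\phi$ in the interior of $U$, which we may choose so as to make $\phi$ Morse. Hence $(U,\Lambda_1)$ is deformation equivalent to a Weinstein domain.

\smallskip
\textit{Step 2: Turning off $\beta$.}

Consider the forms $\Lambda_t+(1-t)\delta\lambda$ with $\delta>0$. By \eqref{positive}, their differentials tame $J_t$ on $U$ for all $t\in[0,1]$. Their Liouville fields point outwards along $\partial U$ when $\delta=0$, hence also when $\delta$ is small. This is a homotopy of Liouville domains from $\Lambda_1$ to
\[\Lambda_0+\delta\lambda=(2\kappa|w|^2+h'+\delta)\lambda+\mu.\]

\smallskip
\textit{Step 3: Back to the product.}

Interpolate linearly between this form and $\lambda+\mu$. Each form on the way is $f\lambda+\mu$ with $f=c|w|^2+g$, where $c\geq0$ is a constant and $g>0$ is as in \eqref{base}. It is a Liouville form, by \eqref{levi} with $t=0$ and with $c/2$ and $g$ in place of $\kappa$ and $h'$. Its Liouville field is
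\[Z=\tfrac12\,w\,\partial_w+a\,Z_S,\qquad a=\frac{g}{f+dg(Z_S)}>0,\]
where $w\,\partial_w$ denotes the real radial field. So $d\phi(Z)=|w|^2+a\,rh'$ is positive on $\partial U$, and this is again a homotopy of Liouville domains.
\end{proof}

For theorem \ref{main:sum} we need a topological lemma, which will serve again in section \ref{sec:almost}. Boundary connected sums $\natural$ are made along the positive boundary.

\begin{lem}\label{absorb}
Let $W$ be an h-cobordism of dimension $2n\geq6$ on a closed connected oriented manifold $M$, with torsion represented by a matrix of size $l$, and let $2\leq k\leq n$. Then
\[V=(M\times[0,1])\,\natural\,Y_k^{\natural l}\qquad\text{and}\qquad V'=W\,\natural\,Y_k^{\natural l}\]
are diffeomorphic relative to $M$. If $W$ is almost complex and $M\times[0,1]$ has the structure of a collar of $M$ in $W$, the diffeomorphism can be chosen to respect the almost complex structures up to homotopy relative to $M$.
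\end{lem}

\begin{proof}
Put $\pi=\pi_1M$. Let $s_1,\dots,s_l\in\pi_kV'$ be the core spheres of the summands, and let $B\in\GL_l(\Z[\pi])$. Write each $\sum_jB_{ij}s_j$ as a sum of terms $\pm gs_j$ with $g\in\pi$. For each term choose a parallel copy $S^k\times\{x\}$ of the $j$-th core, and thicken these spheres to disjoint small copies of $Y_k$. Join the copies belonging to the same $i$ by disjoint thickened arcs, in the homotopy classes prescribed by the elements $g$. This gives disjoint submanifolds $N_1,\dots,N_l$ of $V'$, each a boundary connected sum of copies of $Y_k$.

Each $N_i$ embeds in $\C^n$ as a neighborhood of round spheres lying in disjoint balls and joined by arcs. This embedding respects the almost complex structures up to homotopy; the arcs play no role, since $SO(2n)/U(n)$ is simply connected. In $\C^n$, take the boundary connected sum along the arcs of the flat discs bounded by the round spheres, oriented according to the signs $\pm$. Its boundary is a sphere $\Sigma_i\subset N_i$ which represents $\sum_jB_{ij}s_j$ in $V'$ and is isotopic in $\C^n$ to a round sphere. A tubular neighborhood of $\Sigma_i$ is therefore a copy of $Y_k$, with the correct almost complex structure up to homotopy.

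Joining these neighborhoods to a collar of $M$ gives an embedding $e:V\to V'$ relative to $M$, which respects the almost complex structures up to homotopy. It is a homotopy equivalence with torsion $\tau(W)\pm[B]$, and we choose $B$ to make this zero. The positive boundaries of $V$ and $V'$ have fundamental group $\pi$, because $P_k$ is simply connected. By van Kampen's theorem, excision and duality, the region between $e(\partial_+V)$ and $\partial_+V'$ is an h-cobordism with zero torsion. It is a product, so $e$ is isotopic to a diffeomorphism relative to $M$.
\end{proof}

\begin{proof}[Proof of theorem \ref{main:sum}]
In case (a), the cobordisms $V$ and $V'$ of lemma \ref{absorb} are flexible Weinstein cobordisms from $M$ to $M\#P_k^{\#l}$ and to $M'\#P_k^{\#l}$. By the lemma and (F1) they are Weinstein homotopic, so their positive ends are contactomorphic.

In case (b), put $U=X\times\C^m$ and $U'=(X\cup W)\times\C^m$, using a larger ball for $U'$ so that $U\subset\interior U'$. The inclusion is a homotopy equivalence, and the boundaries of $U$ and $U'$ have fundamental group $\pi_1X$. So $W'=U'\setminus\interior U$ is an h-cobordism. Its torsion is the image of $\tau(W)$ in $\Wh(\pi_1X)$, and is represented by a matrix of size $l$.

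Since $m>m(d)$, theorem \ref{main:weinstein} deforms each of $U$ and $U'$ into the product of a Weinstein domain with $\C$, which is subcritical. Extend the subcritical structure of $U$ by a flexible structure on $W'$, using (F2). We now have two flexible structures on $U'$. Their $2$-forms are homotopic, since this is so on the deformation retract $U$. By (F1) they induce contactomorphic structures on $\partial U'$. Hence $W'$ is a flexible Weinstein h-cobordism from $M$ to $M'$, and case (a) applies.
\end{proof}

\section{Homotopic almost-contact structures}\label{sec:almost}

\begin{thm}\label{main:almost}
For every $n\geq3$ there is a closed connected manifold $M^{2n-1}$ with infinitely many contact structures which are homotopic as almost-contact structures, have exact symplectomorphic symplectizations, and are pairwise non-contactomorphic. They all become contactomorphic after one connected sum with $P_k$, for any $2\leq k\leq n$. Moreover they bound Weinstein structures on one manifold $X$ which are homotopic as non-degenerate $2$-forms and have exact symplectomorphic completions.
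\end{thm}

Thus the number of summands needed in theorem \ref{main:sum} is not determined by the almost-contact structures. As in \cite{Cou}, the final obstruction is Reidemeister torsion. The role of the Chern class is played by a Lagrangian submanifold of the symplectization, which we control through idempotents in symplectic cohomology. Idempotents were used by McLean \cite{McL09} to distinguish boundary connected sums.

We use the following properties of the ring $SH^*$, with rational coefficients, and of the canonical map $c:H^*\to SH^*$.

\begin{itemize}
\item[(S1)] A Liouville subdomain, or a Weinstein neighborhood of a closed exact Lagrangian, has a restriction map on $SH^*$. It is a unital ring homomorphism and commutes with $c$ \cite{Vit99,Rit13}.
\item[(S2)] The restriction map is an isomorphism if the larger domain is obtained from the smaller one by attaching subcritical handles \cite{Cie02}, \cite[section 9]{CO18}.
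\item[(S3)] For a closed spin manifold $Q$, the ring $SH^*(D^*Q)$ is the loop homology ring of $Q$. The map $c$ corresponds to the inclusion of constant loops, so it is injective \cite{Abo15}.
\end{itemize}

From now on $Q=S^1\times S^1\times S^{n-2}$, with the product metric and with coordinates $a,b$ on the first two factors.

\begin{lem}\label{lagrangian}
Let $Y$ be obtained from a disjoint union of Liouville domains $Y^1,\dots,Y^q$ by attaching subcritical handles. Let $K$ be a Lagrangian submanifold of the completion $(\hat Y,\lambda)$, diffeomorphic to $Q$, such that $[\lambda|_K]$ extends to a class in $H^1(\hat Y;\R)$. Then, for some $i$, the image of $H_*(K;\Q)$ in $H_*(Y;\Q)$ lies in the image of $H_*(Y^i;\Q)$.
\end{lem}

\begin{proof}
Represent the extension by a closed form $\eta$ which on the end is pulled back from $\partial Y$. The symplectic vector field dual to $-\eta$ is complete, and its time-one map makes $K$ exact. After applying the Liouville flow we may also assume $K\subset\interior Y$.

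By (S3) and \cite{CJY04}, the quotient of $SH^*(D^*K)$ by a nilpotent ideal is a polynomial or Laurent polynomial ring in one variable over $\Q[\Z^2]$. So its only idempotents are $0$ and $1$. By (S2) we have $SH^*(Y)=\prod_iSH^*(Y^i)$. The units $e_i$ of the factors are idempotents with sum $1$, so some $e_i$ restricts to $1\in SH^*(D^*K)$.

If $y\in H^*(Y;\Q)$ vanishes on this $Y^i$, then $e_i\,c(y)=0$. Restricting gives $c(y|_K)=0$, and so $y|_K=0$. The lemma is the dual statement.
\end{proof}

\begin{proof}[Proof of theorem \ref{main:almost}]
\textit{Step 1: Construction of the Weinstein domains.}

Let $Q^\pm\subset\partial D^*Q$ be the graphs of $\pm da$; on them the Liouville form is $\pm da$. For $a_1\neq a_2$, the graph $Q^-$ contains the disjoint isotropic spheres
\[\Sigma_1=\{a_1\}\times S^1\times\{z_0\},\qquad \Sigma_2=\{(a_2,b_2)\}\times S^{n-2}.\]
Their conformal symplectic normal bundles are trivial: $\Sigma_1$ is a circle, and for $\Sigma_2$ the fiber is a fixed contact plane of $\partial D^*T^2$. Attach Weinstein handles along both spheres and call the result $E$. These handles are subcritical. We have $\pi_1E=\Z$, and $H_*(Q^+)\to H_*(E)$ is onto because $[\Sigma_1]$ and $[\Sigma_2]$ are independent in $H_*(Q)$. Put
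\[X=E\ \natural\ \big(D^*L(5,1)\times\C^{n-3}\big),\qquad M=\partial X,\qquad \pi=\pi_1M=\pi_1X=\Z*\Z/5.\]

The complex bundle $TX$ is trivial. Indeed $Q$ and $L(5,1)$ are parallelizable, and a trivialization over $D^*Q$ can be made to extend over the two handles by multiplying it by maps to $U(n)$ which factor through the second and third factors of $Q$.

Let $t$ generate $\Z/5$. The element $u=t+t^{-1}-1$ is a unit of $\Z[\pi]$, with inverse $t^2+t^{-2}-1$. For $j\in\Z$, let $W_j$ be a flexible Weinstein h-cobordism on $M$ with torsion $\tau_j=[u^j]$. Put $X_j=X\cup W_j$ and $M_j=\partial X_j$. By (F2), all the $M_j$ have exact symplectomorphic symplectizations, and all the $X_j$ have exact symplectomorphic completions. By theorem \ref{main:sum}, all the $M_j\#P_k$ are contactomorphic.

It remains to show that infinitely many $X_j$ are formally the same, and that each contactomorphism class contains only finitely many $M_j$.

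\smallskip
\textit{Step 2: Infinitely many $X_j$ are formally the same.}

We first split a smooth summand $Y_2$ off $X$. Let $\Delta_0\cong S^{n-2}\times D^n$ be the part of $D^*Q$ over $\{(a_2,b_2)\}\times S^{n-2}$. It has codimension two and trivial normal bundle. It misses $\Sigma_1$, and its boundary contains $\Sigma_2$ as $S^{n-2}\times\{\mathrm{pt}\}$. Since $\pi_{n-2}O(n-1)\to\pi_{n-2}O(n+1)$ is onto, the framing of $\Sigma_2$ is homotopic to the sum of a framing in $\partial\Delta_0$ and the normal framing of $\Delta_0$. So $\Delta_0$ extends across the handle by an $(n-1)$-handle, which turns it into a properly embedded disc $\Delta\subset X$ of codimension two.

The torus $S^1\times S^1\times\{z_0\}\subset Q^+$ meets $\partial\Delta$ transversally in one point. Its circle $\{a=a_1\}$ is null-homotopic in $M\setminus\partial\Delta$: rotate the covector from $da$ towards $-da$, and then use the $2$-handle. The meridian of $\partial\Delta$ is a commutator involving this circle, so it is null-homotopic there too. Thus $X$ is obtained from the exterior $X^\flat$ of $\Delta$ by attaching a $2$-handle along a circle which is null-homotopic in $\partial X^\flat$. As $X$ is parallelizable, $X$ is diffeomorphic to $X^\flat\,\natural\,Y_2$.

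By the classification of h-cobordisms, $X_j$ is diffeomorphic to $(X^\flat\cup W_j^\flat)\,\natural\,Y_2$, where $W_j^\flat$ is the h-cobordism on $\partial X^\flat$ with torsion $\tau_j$. Lemma \ref{absorb} now gives diffeomorphisms $X_j\cong X$.

The almost complex structures of the $X_j$, carried to $X$, all have trivial complex tangent bundle. The homotopy class of such a structure is determined by an element of $[X,O(2n)]/[X,U(n)]$. As $X$ has the homotopy type of an $n$-complex, this set is the cokernel of the realification $K^{-1}(X)\to KO^{-1}(X)$. The cokernel is finitely generated and killed by $2$, hence finite. So infinitely many of these structures are homotopic, and then so are the almost-contact structures they induce on $M$.

\smallskip
\textit{Step 3: The torsion of a symplectomorphism of $SM$.}

Let $\zeta=e^{2i\pi/5}$. Let $\rho:\pi\to\C^*$ be trivial on the factor $\Z$ and send $t$ to $\zeta$. For $\tau\in\Wh(\pi)$ put $|\tau|=|\det\rho(\tau)|$. Suppose that $g:M\to M$ is a homotopy equivalence induced by an exact symplectomorphism $\Phi$ of $SM$, and that $g$ acts trivially on $H_1(M;\Z)$. We claim that
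\begin{equation}\label{torsion}
|\tau(g)|=1.
\end{equation}

Let $\iota:\tilde M\to\tilde X$ be the inclusion of the five-fold covers defined by $\rho$. The domain $\tilde X$ is the boundary connected sum of $D^*S^3\times\C^{n-3}$ and of five copies $E_i=t^iE_0$ of $E$. Let $Q_i\subset\tilde M$ be the copy of $Q^+$ in $E_i$. It is Lagrangian in $S\tilde M$, and its Liouville class $[da]$ extends to $\tilde M$. The maps $g$ and $\Phi$ have lifts $\tilde g$ and $\tilde\Phi$ commuting with $t$.

View $S\tilde M$ inside the completion of $\tilde X$. Since $\tilde\Phi$ is exact and $H^1(\tilde X;\R)=H^1(\tilde M;\R)$, lemma \ref{lagrangian} applies to $\tilde\Phi^r(Q_0)$ for every $r\in\Z$. So $\iota_*\tilde g_*^rH_*(Q_0;\Q)$ lies in the homology of one of the six summands of $\tilde X$. Which one can be read in degree one, where this subspace is a line in $H_1(\tilde X;\Q)=\bigoplus_iH_1(E_i;\Q)$. After composing the lifts with a power of $t$, we may assume that $\tilde g_*$ preserves the line $H_1(E_0;\Q)$. Then
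\begin{equation}\label{preserved}
\iota_*\tilde g_*^rH_*(Q_0;\Q)\subset H_*(E_0;\Q)\qquad\text{for all }r\in\Z.
\end{equation}

Let $\mathcal H_d$ be the $\zeta$-eigenspace of $t$ in $H_d(\tilde M;\C)$; note that $\mathcal H_0=0$. We show that $\tilde g_*^r$ has rational trace on $\mathcal H_d$ for $1\leq d\leq n-1$. Put $e=\sum_i\zeta^{-i}t^i$. Choose classes $x_\nu\in H_d(Q_0;\Q)$ mapping to a basis of $H_d(E_0;\Q)$. The classes $\iota_*ex_\nu$ then form a basis of the $\zeta$-eigenspace of $H_d(\tilde X;\C)$.

For $d\leq n-2$ the map $\iota_*$ is an isomorphism. So the $ex_\nu$ form a basis of $\mathcal H_d$, in which $\tilde g_*^r$ has a rational matrix by \eqref{preserved}.

For $d=n-1$ the map $\iota_*$ is onto. Its kernel is spanned by the boundaries $F_i=t^iF_0$ of the cotangent fibers in the $E_i$, together with a $t$-invariant class if $n=3$. In $\tilde M$ we have the intersection numbers
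\[eF_0\cdot Q_0=\pm1,\qquad ex_\nu\cdot Q_0=0,\]
the latter because $Q_0$ can be pushed off itself by rotating $da$ towards $db$. So the $ex_\nu$ and $eF_0$ form a basis of $\mathcal H_{n-1}$. The diagonal entries of $\tilde g^r_*$ at the $ex_\nu$ are rational by \eqref{preserved}. The last diagonal entry is
\[\pm(\tilde g_*^reF_0)\cdot Q_0=\pm\,eF_0\cdot\tilde g_*^{-r}[Q_0].\]
Since $F_i$ bounds in $\tilde X$, the number $F_i\cdot y$ depends only on $\iota_*y$. By \eqref{preserved}, $\iota_*\tilde g_*^{-r}[Q_0]$ is a rational multiple of $\iota_*[Q_0]$. So this entry is rational too.

By Newton's identities, $\det(\tilde g_*|\mathcal H_d)$ is rational for $d\leq n-1$. It is also an algebraic unit, being a product of eigenvalues of an automorphism of the lattice $H_d(\tilde M;\Z)/\text{torsion}$. Hence it equals $\pm1$. By Poincar\'e duality, $|\det(\tilde g_*|\mathcal H_d)|=1$ for all $d$. Finally, the torsion of a self-equivalence of a finite based complex of vector spaces is the alternating product of its determinants on homology (apply \cite[theorem 3.2]{Mil66} to the mapping cone). This proves \eqref{torsion}.

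\smallskip
\textit{Step 4: Each contactomorphism class contains finitely many $M_j$.}

Let $f_j:M\to M_j$ be the homotopy equivalence given by $W_j$. Since $M$ has odd dimension, the duality theorem \cite[section 10]{Mil66} gives $\tau(f_j^{-1})=-\tau_j-\bar\tau_j$. Hence $|\tau(f_j^{-1})|=|\rho(u)|^{-2j}$.

Suppose that infinitely many $M_j$ are contactomorphic. The group $H_1(M;\Z)=\Z\oplus\Z/5$ has finitely many automorphisms. So there are $i\neq j$ and a contactomorphism $\Psi:M_i\to M_j$, preserving coorientations, such that $g=f_j^{-1}\Psi f_i$ acts trivially on $H_1(M;\Z)$. By (F2), $g$ is induced by an exact symplectomorphism of $SM$. Since $\Psi$ is a diffeomorphism,
\[\tau(g)=\tau(f_j^{-1})-g_*\tau(f_i^{-1}),\]
and since $g_*$ preserves $\rho$, we get $|\tau(g)|=|\rho(u)|^{2(i-j)}$. But $|\rho(u)|=1-2\cos(2\pi/5)\neq1$, which contradicts \eqref{torsion}.
\end{proof}

\end{document}
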